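\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{fact}[thm]{Fact}

\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\genus}{\operatorname{genus}}
\numberwithin{equation}{section}

\begin{document}

\title{Commuting rational functions in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the pairs of rational functions of degree at least two that commute under composition, over an algebraically closed field of any characteristic. Such a pair has a common iterate, or has one up to a Frobenius map, or is a finite quotient of a pair of affine maps of a one-dimensional algebraic group. This extends the theorem of Fatou, Julia and Ritt to positive characteristic, with no hypothesis on degrees, ramification or separability.
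\end{abstract}
\maketitle

\section{Introduction}

\noindent
We fix an algebraically closed field $k$ of characteristic $p\ge 0$; all curves, maps and algebraic groups are over $k$. A nonconstant $f\in k(x)$ is viewed as a self-map of $\PP$. We write $f^n$ for its $n$th iterate and $s(f)$ for its separable degree. If $p>0$ and $q>1$ is a power of $p$, then $\phi_q$ is the map $x\mapsto x^q$.

A \emph{group curve} is a connected one-dimensional algebraic group $A$, hence $\Ga$, $\Gm$ or an elliptic curve, and $\bar A$ is its smooth projective model. An \emph{affine map} between group curves is a nonconstant homomorphism followed by a translation. Call a pair $f,g\in k(x)$ \emph{dynamically affine} if there are a group curve $A$, a finite group $\Sigma$ of affine automorphisms of $A$, a quotient map $\pi\colon \bar A\to \bar A/\Sigma\cong\PP$, and affine maps $F,G\colon A\to A$ with
$$f\circ\pi=\pi\circ F,\qquad g\circ \pi=\pi\circ G.$$
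This yields the power maps, Chebyshev maps and Latt\`es maps, and for $p>0$ also the additive and subadditive polynomials; see \cite{Br}.

Over $\mathbb C$, two commuting rational functions of degree at least $2$ have a common iterate or form a dynamically affine pair. This is the theorem of Ritt \cite{Ri}, after Fatou \cite{Fa} and Julia \cite{Ju}; other proofs are due to Eremenko \cite{Er} and Pakovich \cite{P3}. For $p>0$, parts of Ritt's decomposition theory of polynomials survive \cite{Za}, but we know of no earlier classification of commuting pairs, even of polynomials. We give one here.

\begin{thm}\label{main}
Let $f,g\in k(x)$ have degree at least $2$, and suppose $f\circ g=g\circ f$. Then at least one of the following holds:
\begin{enumerate}
\item $f^a=g^b$ for some $a,b\ge1$;
\item $p>0$, and after conjugating $f,g$ by one M\"obius transformation and possibly interchanging them, we have $f,g\in\Fq(x)$ and $f^a=\phi_q\circ g^b$, for some power $q>1$ of $p$ and some $a\ge1$, $b\ge0$;
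\item the pair $f,g$ is dynamically affine.
\end{enumerate}
In particular, if $f$ and $g$ are separable, then $(1)$ or $(3)$ holds.
\end{thm}

\noindent
Alternative (2) appears because every element of $\Fq(x)$ commutes with $\phi_q$. The polynomials $x+x^p$ and $x+x^p+x^{p^2}$ are an instance of (3) with $A=\Ga$. The proof also covers $p=0$, where the result is Ritt's.

The analytic proofs over $\mathbb C$ start from repelling periodic points, which make no sense over $\bar{\mathbb F}_p$, and the algebraic proofs count ramification in a way that fails for wild covers. Our argument instead resembles the method by which van den Dries and Goldbring \cite{DG} globalize contractive local groups. They first adapt a neighborhood to a self-map by intersecting its images (\cite{DG}, Lemma 4.3). They then move an arbitrary finite configuration, by a high iterate of the map, to a place where a uniform local fact applies to it, and injectivity brings the conclusion back (\cite{DG}, Corollary 3.2). The outcome is an actual group, to which a classification theorem applies. Our self-map is the correspondence $f^ag^{-b}$, made into an automorphism of a field. Intersections of neighborhoods become composita of subfields, the finite configuration is the set of roots of a polynomial, and the uniform fact is a bound on the genus.

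Three ideas have earlier sources. The stabilizing degrees in Lemma~\ref{stable} are the limit degrees of difference algebra; their relation to Willis's tidy subgroups \cite{Wi} is studied in \cite{CH}. Over $\mathbb C$, Pakovich \cite{P1,P2} showed that semiconjugacies, and infinite families of irreducible fiber products of genus $0$, force Galois closures of genus at most $1$; Lemma~\ref{genus} is a statement of this kind. Recognizing a coset by its large stabilizer is familiar from work on the Manin--Mumford conjecture, for example \cite{Hi}.

Section 2 turns towers of covers of genus at most $1$ into group curves. Section 3 produces such towers from an automorphism of a field. In Section 4 we deduce Theorem~\ref{main}, describe the pairs with a common iterate, and list the commuting polynomials.

\medskip\noindent
We end with some conventions. A \emph{function field} is a finitely generated extension of $k$ of transcendence degree $1$; it is \emph{rational} if it is $k$-isomorphic to $k(x)$. Maps between fields are the identity on $k$, and $[E':E]_s$ is the separable degree. The following standard facts about an extension $E\subseteq E'$ of function fields are in \cite{St}, Chapter 3.
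\begin{itemize}
\item If $E'/E$ is purely inseparable of degree $p^r$, then $E=(E')^{p^r}$, and the two fields have the same genus.
\item (Hurwitz) $\genus(E')-1\ge [E':E]_s\,(\genus(E)-1)$.
\item (Castelnuovo) If $E'=E_1E_2$, where $E_i$ is a function field of genus $g_i$ and $[E':E_i]=n_i$, then
$\genus(E')\le n_1g_1+n_2g_2+(n_1-1)(n_2-1)$.
\end{itemize}

\section{Group curves and Dickson's theorem}

\noindent
Group curves are written additively unless we are computing in $\Gm$. An affine map $\lambda$ has a \emph{linear part} $\lambda_0=\lambda-\lambda(0)$. A \emph{coset} in $A\times A$ will mean a coset of a connected one-dimensional closed subgroup.

A \textbf{group model} of a function field $E$ consists of a group curve $A$, a finite group $\Sigma$ of affine automorphisms of $A$ containing no nontrivial translation, and an identification $E=k(A)^\Sigma$. An endomorphism of $E$ is \textbf{affine} for this model if it is the restriction of $F^*\colon k(A)\to k(A)$ for some affine map $F\colon A\to A$. A composite of affine endomorphisms is affine.

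\begin{lemma}\label{linear}
Let $\lambda\colon A\to A'$ be affine and let $s$ be an affine automorphism of $A$. If $\lambda\circ s=t\circ\lambda$ for a translation $t$, then $s$ is a translation.

Consequently, if $\Gamma$ is a finite group of affine automorphisms of $A$ and $T$ is its subgroup of translations, then $(A/T,\Gamma/T)$ is a group model of $k(A)^\Gamma$.
\end{lemma}

\begin{proof}
We have $\lambda_0\circ(s_0-1)=0$. So the image of $s_0-1$ is finite and connected, and $s_0=1$. As $T$ is normal in $\Gamma$, the group $\Gamma/T$ acts by affine automorphisms on the group curve $A/T$. Now apply the first statement to $A\to A/T$.
\end{proof}

\begin{fact}[Dickson \cite{Di}; see also \cite{Fab}]\label{dickson}
A finite subgroup of $\PGL_2(k)$ fixes a point of $\PP$, or preserves a set of two points, or is isomorphic to $A_4$, $S_4$, $A_5$, $\PSL_2(\Fq)$ or $\PGL_2(\Fq)$ for a power $q$ of $p$.
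\end{fact}

\begin{prop}\label{tower}
Let $E_0\subseteq E_1\subseteq\cdots$ be function fields of genus at most $1$, Galois over $E_0$ and of unbounded degree over $E_0$. Then there is a number $B$ such that, for infinitely many $j$, the field $E_j$ is the function field of a group curve on which $\Gal(E_j/E_0)$ acts by affine automorphisms, with translation subgroup of index at most $B$.
\end{prop}

\begin{proof}
We may assume that the inclusions are strict. Put $\Gamma_j=\Gal(E_j/E_0)$. Every automorphism of an elliptic curve, as a variety, is affine, and there are at most $24$ linear parts. So $B=24$ works if infinitely many $E_j$ have genus $1$.

Otherwise all $E_j$ are rational and $\Gamma_j\subseteq\PGL_2(k)$. The normal subgroups $\Gal(E_j/E_i)$, $0\le i\le j$, form a chain in $\Gamma_j$ with $j$ strict inclusions. In the groups named at the end of Fact~\ref{dickson}, such a chain has at most three strict inclusions. So for $j\ge4$ the group $\Gamma_j$ fixes a point or preserves a pair of points. If it preserves a pair, say $\{0,\infty\}$, then it acts on $\Gm$ by maps $cx^{\pm1}$. If this happens infinitely often, take $B=2$.

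In the remaining case, for all large $j$ the group $\Gamma_j$ preserves no pair and acts on $\Ga$ by maps $\alpha x+\beta$. Let $T_j$ be its translation subgroup. Then $\Gamma_j/T_j$ embeds in $k^\times$ and is cyclic. If $T_j$ were trivial, $\Gamma_j$ would have a finite fixed point, and so preserve a pair. Hence $p>0$, and $T_j$ is a nontrivial $p$-group of index prime to $p$.

Fix one such index $i$. For $j>i$, let $N$ be the kernel of $\Gamma_j\to\Gamma_i$. Suppose $N$ contains a map $\alpha x+\beta$ with $\alpha\ne1$. Taking commutators with $T_j$, we see that $N$ contains $(\alpha-1)T_j=T_j$. Then $\Gamma_i$ has order prime to $p$, which is false. Thus $N\subseteq T_j$, and $B=|\Gamma_i|$ works.
\end{proof}

\noindent
The next two lemmas let us recognize affine endomorphisms.

\begin{lemma}\label{stab}
Let $C\subseteq A\times A$ be an irreducible closed curve whose projections to $A$ are nonconstant, of degrees $d_1$ and $d_2$. If more than $2d_1d_2$ translations of $A\times A$ preserve $C$, then $C$ is a coset.
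\end{lemma}

\begin{proof}
The stabilizer $S$ of $C$ is a closed subgroup of $A\times A$. If it is infinite, then it has a connected one-dimensional closed subgroup, and $C$ is a coset of that subgroup.

Suppose $S$ is finite. Then there are $c_1,c_2\in C$ with $C-c_1\ne C-c_2$, and $S$ lies in both of these curves. The connected group $A\times A$ acts on the surface $\bar A\times\bar A$, so their closures are numerically equivalent to the closure $\bar C$ of $C$. Hence $|S|\le \bar C\cdot\bar C\le 2d_1d_2$, the last step being the Castelnuovo--Severi inequality (\cite{Ha}, Exercise V.1.9).
\end{proof}

\begin{lemma}\label{lift}
Let $(A,\Sigma)$ be a group model, $\pi\colon\bar A\to X=\bar A/\Sigma$ the quotient map, and $h\colon X\to X$ a nonconstant morphism. Suppose there is a coset $C\subseteq A\times A$ with $\pi(b)=h(\pi(a))$ for all $(a,b)\in C$. Then $h^*$ is affine.
\end{lemma}

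\begin{proof}
As $\pi$ and $h$ are finite, both projections $C\to A$ are nonconstant, and so they are surjective. The fibers of the first one are the orbits of a finite subgroup $0\times W$. For $w\in W$ we get $\pi(b+w)=\pi(b)$ for all $b\in A$. So translation by $w$ belongs to $\Sigma$, and $w=0$. Thus the first projection is bijective.

It is also separable. Indeed, for a generic point $(a,b)$ of $C$, the field $k(b)$ is separable over $k(\pi(b))$, which is contained in $k(a)$. So the first projection is an isomorphism, and $C$ is the graph of a morphism $F$. This morphism is affine because $C$ is a coset, and $\pi\circ F=h\circ\pi$.
\end{proof}

\begin{lemma}\label{descent}
Let $M$ have a group model, let $\rho$ be an affine endomorphism of $M$, and let $L$ be a field with $\rho M\subseteq L\subseteq M$. Then $L$ has a group model such that every affine endomorphism of $M$ mapping $L$ into $L$ restricts to an affine endomorphism of $L$.
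\end{lemma}

\begin{proof}
Let $(A,\Sigma)$ be the model of $M$, with quotient map $\pi$. Let $\rho$ come from the affine map $R$, and let $W$ be the group of $k$-points of $\ker R_0$, acting by translations. For $s\in\Sigma$ we have $\pi\circ R\circ s=\pi\circ R$. Since $A$ is irreducible, this gives $R\circ s=s'\circ R$ for some $s'\in\Sigma$. Hence $s_0(W)=W$.

So $W\Sigma$ is a group of affine automorphisms of $A$ that leave $\pi\circ R$ unchanged. Its order $|W||\Sigma|$ is the separable degree of $\pi\circ R$, which is $[k(A):\rho M]_s$. Therefore $k(A)/\rho M$ is normal, with automorphism group $W\Sigma$.

It follows that $k(A)/L$ is normal, with automorphism group $\Gamma\subseteq W\Sigma$, and that $k(A)^\Gamma$ is purely inseparable over $L$, of degree $Q$ say. Then
$$L=\big(k(A)^\Gamma\big)^{Q}=\big(k(A)^{Q}\big)^\Gamma .$$
Here $k(A)^Q$ is the function field of the Frobenius twist $A^{(Q)}$ (of $A$ itself if $Q=1$), and $\Gamma$ acts on this twist by affine automorphisms. Lemma~\ref{linear} now gives a group model $(A',\Sigma')$ of $L$, such that the inclusion $k(A')\subseteq k(A)$ comes from a surjective homomorphism $\lambda\colon A\to A'$.

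Suppose an endomorphism of $M$ comes from the affine map $F$ and maps $L$ into $L$. The image of the graph of $F$ under $\lambda\times\lambda$ is a coset in $A'\times A'$, and Lemma~\ref{lift} applies to this coset and the restricted endomorphism.
\end{proof}

\section{Transport along an automorphism}

\noindent
In this section $\Omega$ is the union of an increasing chain of rational function fields, $L\subseteq\Omega$ is a function field, and $\theta$ is an automorphism of $\Omega$. By L\"uroth's theorem, \emph{every function field contained in $\Omega$ is rational}.

For function fields $E,E'\subseteq\Omega$, put $\langle E:E'\rangle=[EE':E']/[EE':E]$. Any common finite extension can replace $EE'$ here, so $\langle E:E'\rangle\langle E':E''\rangle=\langle E:E''\rangle$. For an automorphism $\gamma$ of $\Omega$ it follows that
$$\delta(\gamma):=\langle E:\gamma E\rangle$$
does not depend on $E$, and that $\delta$ is a homomorphism to $\mathbb Q_{>0}$. If $\gamma E\subseteq E$, then $\delta(\gamma)=[E:\gamma E]$. Using separable degrees, we get a homomorphism $\delta_s$ in the same way.

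\begin{lemma}\label{stable}
There are $n\ge0$ and integers $e,e'\ge1$ such that the fields
$$M:=L\cdot\theta L\cdots\theta^nL,\qquad M_i:=M\cdot\theta M\cdots\theta^iM$$
satisfy $[M_{i+1}:M_i]_s=e$ and $[M_{i+1}:\theta M_i]_s=e'$ for all $i\ge0$. Moreover, $e'/e=\delta_s(\theta)$.
\end{lemma}

\begin{proof}
Put $L_n=L\cdot\theta L\cdots\theta^nL$. The extension $L_{n+2}/L_{n+1}$ arises from $\theta L_{n+1}/\theta L_n$ by taking composita with $L$. The extension $L_{n+2}/\theta L_{n+1}$ arises from $L_{n+1}/\theta L_n$ by taking composita with $\theta^{n+2}L$. So the sequences $[L_{n+1}:L_n]_s$ and $[L_{n+1}:\theta L_n]_s$ are nonincreasing. Choose $n$ from which on both are constant, and note that $M_i=L_{n+i}$. The last statement is the definition of $\delta_s(\theta)$, with $E=M$.
\end{proof}

\noindent
We keep this notation, and extend $\theta$ to an algebraic closure of $\Omega$. For all $i,j\ge0$ we have
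\begin{equation}\label{degrees}
M_{i+j}=M_i\cdot\theta^iM_j,\qquad [M_{i+j}:M_i]_s=e^j,\qquad [M_i:\theta^iM]_s=(e')^i .
\end{equation}
The last equality comes from the chain $\theta^iM\subseteq\theta^{i-1}M_1\subseteq\cdots\subseteq M_i$.

Let $N_j$ be the separable closure of $M$ in $M_j$, so $[N_j:M]=e^j$. Let $E_j$ be the Galois closure of $N_j/M$. The field $E_j$ need not lie in $\Omega$.

\begin{lemma}\label{genus}
If $e'\ge2$, then every $E_j$ has genus at most $1$.
\end{lemma}

\begin{proof}
Fix $j$ and put $m=e^j$. Write $N_j=M(y)$, and let $Z$ be the set of the $m$ conjugates of $y$ over $M$, so $E_j=M(Z)$. We move $Z$ by $\theta^i$ and consider
$$D_i:=M_i(\theta^iZ).$$

\medskip\noindent
\textbf{Claim:} The genus of $D_i$ is bounded in terms of $m$ alone.

\medskip\noindent
By \eqref{degrees}, $M_{i+j}$ is purely inseparable over $M_i(\theta^iy)$, and so $\theta^iy$ has degree $m$ over $M_i$. Thus the elements of $\theta^iZ$, which are conjugate over $\theta^iM$, remain conjugate over $M_i$. Each of them generates over $M_i$ a copy of the field $M_i(\theta^iy)$. That field lies in $\Omega$, so it is rational.

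Hence $D_i$ is a compositum of $m$ rational function fields, each of degree $m$ over $M_i$, and $[D_i:M_i]\le m!$. Adjoin these fields one at a time. By Castelnuovo's inequality, each step takes a field of genus $g$ to one of genus at most $mg+m\cdot m!$. This proves the claim.

\medskip\noindent
Now $D_i$ contains $\theta^iE_j$, and \eqref{degrees} gives
$$[D_i:\theta^iE_j]_s\ \ge\ \frac{[M_i:\theta^iM]_s}{[\theta^iE_j:\theta^iM]}\ \ge\ \frac{(e')^i}{m!}.$$
Take $i$ so large that the right side exceeds the bound in the claim. By the Hurwitz inequality, $\theta^iE_j$ then has genus at most $1$. Since $\theta^i$ maps $E_j$ isomorphically onto $\theta^iE_j$, the same holds for $E_j$.
\end{proof}

\begin{prop}\label{affine}
Suppose $e,e'\ge2$. Let $\sigma,\tau$ be automorphisms of $\Omega$ that commute with $\theta$ and map $L$ into $L$. Then they map $M$ into $M$, and $M$ has a group model for which $\sigma|M$ and $\tau|M$ are both affine.
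\end{prop}

\begin{proof}
Both $\sigma$ and $\tau$ map each $\theta^iL$ into itself. So they map each of $M$, $M_j$ and $N_j$ into itself. Put $d=\max\{\delta(\sigma),\delta(\tau)\}$.

By Lemma~\ref{genus}, Proposition~\ref{tower} applies to $M=E_0\subseteq E_1\subseteq\cdots$. Let $B$ be as given there, and choose one of the infinitely many indices $j$ so that
\begin{equation}\label{large}
e^j>2B^4d .
\end{equation}
Thus $E_j=k(A_j)$ for a group curve $A_j$, the group $\Gamma=\Gal(E_j/M)$ acts affinely, and its translation subgroup $T$ has index at most $B$. Put
$$H=\Gal(E_j/N_j),\qquad A=A_j/T,\qquad A'=A_j/(H\cap T).$$
By Lemma~\ref{linear}, $(A,\Gamma/T)$ is a group model of $M$. We show that $\sigma|M$ is affine for it; the argument for $\tau$ is the same.

Let $X$ and $X'$ be the smooth projective curves with function fields $M$ and $N_j$. The inclusions of fields give a commutative square
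$$\begin{array}{ccc}
\bar A' & \xrightarrow{\ \iota\ } & \bar A\\[2pt]
{\scriptstyle\pi'}\big\downarrow & & \big\downarrow{\scriptstyle\pi}\\[2pt]
X' & \xrightarrow{\ \varpi\ } & X .
\end{array}$$
Here $\pi$ and $\pi'$ have degree at most $B$. The map $\iota\colon A'\to A$ is the quotient by the group of translations $T'=T/(H\cap T)$, and
$$\deg\iota\ \ge\ [\Gamma:H]/[\Gamma:T]\ \ge\ e^j/B .$$
The automorphism $\sigma$ induces self-maps $h$ of $X$ and $h'$ of $X'$, with $\varpi\circ h'=h\circ\varpi$. Both have degree $\delta(\sigma)\le d$.

Let $C'$ be an irreducible component of the curve
$$\{(a,b)\in A'\times A':\ \pi'(b)=h'(\pi'(a))\}.$$
Its projections are nonconstant, of degrees $d_1\le B$ and $d_2\le Bd$. Put $C=(\iota\times\iota)(C')$. This is an irreducible closed curve in $A\times A$ on which $\pi(b)=h(\pi(a))$, so its first projection has degree at most $B$.

The map $C'\to A$, $(a,b)\mapsto\iota(a)$, has degree at least $\deg\iota$. It is the composite of $C'\to C$ with the first projection of $C$. Therefore, by \eqref{large},
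$$\deg(C'\to C)\ \ge\ e^j/B^2\ >\ 2B^2d\ \ge\ 2d_1d_2 .$$
But $\iota\times\iota$ is an \'etale Galois cover with group $T'\times T'$. So the degree of $C'\to C$ is the number of elements of $T'\times T'$ that preserve $C'$. By Lemma~\ref{stab}, $C'$ is a coset, and hence so is $C$. Lemma~\ref{lift} shows that $\sigma|M=h^*$ is affine.
\end{proof}

\section{The structure of commuting pairs}

\noindent
In this section $f,g\in k(x)$ commute and have degree at least $2$. Put $L=k(x)$, and let $\sigma,\tau$ be the commuting endomorphisms $r\mapsto r\circ f$ and $r\mapsto r\circ g$ of $L$. Let $\Omega$ be the direct limit of the system $L\to L\to\cdots$ in which every arrow is $\sigma\tau$, and identify $L$ with the first term. Then $\sigma$ and $\tau$ extend to commuting automorphisms of $\Omega$, and
$$\Omega=\bigcup_{m\ge0}(\sigma\tau)^{-m}L .$$
So Section 3 applies to $\Omega$, with $\delta(\sigma)=\deg f$ and $\delta_s(\sigma)=s(f)$, and likewise for $\tau$ and $g$. Two more ingredients are needed for the case $e=e'=1$.

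\begin{fact}[Lang \cite{La}]\label{lang}
Let $p>0$, and let $q>1$ be a power of $p$. Every $\mu\in\PGL_2(k)$ equals $\nu\circ(\nu^{(q)})^{-1}$ for some $\nu\in\PGL_2(k)$, where $\nu^{(q)}$ is obtained by raising the coefficients of $\nu$ to the power $q$. Hence $\mu\circ\phi_q$ is conjugate to $\phi_q$.
\end{fact}

\begin{lemma}\label{mobius}
A M\"obius transformation $\mu$ that commutes with $f$ has finite order.
\end{lemma}

\begin{proof}
The map $\mu$ permutes the finitely many fixed points of $f$. Replacing $\mu$ by a power and changing the coordinate, we may assume that $f$ and $\mu$ both fix $\infty$. If $f$ has a finite pole, move it to $0$. If not, $f$ is a polynomial of degree at least $2$, and we move a finite fixed point of $f$ to $0$. In both cases a further power of $\mu$ fixes $0$, and so has the form $\alpha x$. Compare leading terms in $f(\alpha x)=\alpha f(x)$, at $0$ in the first case and at $\infty$ in the second. This shows that $\alpha$ is a root of unity.
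\end{proof}

\medskip\noindent
\textbf{Proof of Theorem \ref{main}.} We may assume $s(f)\le s(g)$. First we choose $a\ge1$ and $b\ge0$ with
$$1\le s(f)^a/s(g)^b<2 .$$
If $s(f)=1$, take $a=1$ and $b=0$. Otherwise the set of numbers $a\log s(f)-b\log s(g)$ with $a,b\ge1$ contains $0$ or is dense in $\mathbb R$, so a choice is again possible.

Put $\theta=\sigma^a\tau^{-b}$, and take $M,e,e'$ as in Lemma~\ref{stable}. Then $e\le e'<2e$, so either $e,e'\ge2$ or $e=e'=1$. Choose $m$ such that $\rho:=(\sigma\tau)^m$ satisfies $\rho M\subseteq L$. Thus
$$\rho M\subseteq L\subseteq M .$$

\medskip\noindent
\textbf{Case 1:} $e,e'\ge2$. By Proposition~\ref{affine}, $M$ has a group model for which $\sigma$ and $\tau$ are affine. Then $\rho$ is affine too. By Lemma~\ref{descent}, $L$ has a group model for which $\sigma$ and $\tau$ are affine. This says that the pair $f,g$ is dynamically affine, which is (3).

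\medskip\noindent
\textbf{Case 2:} $e=e'=1$. Write $P(E)$ for the perfect closure of a field $E$. Automorphisms of $\Omega$ extend uniquely to $P(\Omega)$. The field $M_1$ is purely inseparable over both $M$ and $\theta M$, so $\theta P(M)=P(M)$. As $\theta$ commutes with $\rho$, also $\theta P(\rho M)=P(\rho M)$. The extension $P(M)/P(\rho M)$ is finite and separable. So it has only finitely many intermediate fields, which $\theta$ permutes, and $P(L)$ is one of them. After multiplying $a$ and $b$ by one positive integer, we may therefore assume that $\theta P(L)=P(L)$.

Now $L\cdot\theta L$ is purely inseparable over both $L$ and $\theta L$. Hence either $\theta L=L$, or $p>0$ and one of $\theta L$, $\theta^{-1}L$ equals $L^q$ for a power $q>1$ of $p$.

Suppose $\theta L=L$. Then $\theta|L$ is given by a M\"obius transformation $\mu$ that commutes with $f$ and $g$, and $f^a=\mu\circ g^b$. Comparing degrees gives $b\ge1$. By Lemma~\ref{mobius}, $\mu$ has finite order $r$. So $f^{ar}=g^{br}$, which is (1).

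Suppose $\theta L=L^q=k(x^q)$. Then $\theta|L$ is given by a map $u=\mu\circ\phi_q$, with $\mu$ a M\"obius transformation. The map $u$ commutes with $f$ and $g$, and $f^a=u\circ g^b$. By Fact~\ref{lang} we can change the coordinate so that $u=\phi_q$. A rational function commuting with $\phi_q$ lies in $\Fq(x)$, so (2) holds. If $\theta^{-1}L=L^q$, the same argument gives $g^b=\phi_q\circ f^a$ in a suitable coordinate. Then $b\ge1$, and (2) holds with $f$ and $g$ interchanged.

Finally, (2) makes one of $f,g$ inseparable, which gives the last statement of the theorem. \qed

\medskip\noindent
The field $\Omega$ also shows where the pairs in alternative (1) come from. Each is a quotient of two iterates of a single map, twisted by symmetries of that map. Over $\mathbb C$ such pairs are studied in \cite{Ri} and \cite{P3}.

\begin{prop}
Suppose $f^a=g^b$ with $a,b\ge1$. Then there are nonconstant $\pi,h\in k(x)$, integers $r,t\ge1$, and M\"obius transformations $\mu,\nu$ of finite order, commuting with each other and with $h$, such that
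$$f\circ\pi=\pi\circ\mu\circ h^r,\qquad g\circ\pi=\pi\circ\nu\circ h^t .$$
\end{prop}

\begin{proof}
In the abelian group $\Gamma$ generated by $\sigma$ and $\tau$, the subgroup generated by $\sigma$ has finite index, and $\delta(\sigma)>1$. So $\delta|\Gamma$ has finite kernel, and its image is generated by $\delta(\eta)$ for some $\eta\in\Gamma$ with $\delta(\eta)>1$.

Let $\Gamma^+=\{\gamma\in\Gamma:\delta(\gamma)\ge1\}$, and let $K$ be the compositum of the fields $\gamma L$ with $\gamma\in\Gamma^+$. Since $\sigma L\subseteq L$, the finitely many $\gamma$ with $1\le\delta(\gamma)<\delta(\sigma)$ suffice to generate $K$. So $K$ is a rational function field, and $\Gamma^+$ maps it into itself. Write $\sigma=\zeta\eta^r$ and $\tau=\zeta'\eta^t$ with $\zeta,\zeta'\in\ker\delta$. In a coordinate on $K$, the inclusion $L\subseteq K$ gives $\pi$, and $\eta,\zeta,\zeta'$ give $h,\mu,\nu$.
\end{proof}

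\noindent
For polynomials, alternative (3) can be made explicit. Let $D_n$ be the polynomial with $D_n(x+x^{-1})=x^n+x^{-n}$. For $p>0$, a polynomial is \emph{additive} if it has the form $\sum_i c_ix^{p^i}$.

\begin{thm}
Let $p>0$, and suppose $f$ and $g$ are polynomials that satisfy neither $(1)$ nor $(2)$ of Theorem~\ref{main}. Then, after conjugation by one polynomial of degree $1$, one of the following holds:
\begin{enumerate}
\item[(a)] $f=\alpha x^m$ and $g=\beta x^n$, with $\alpha,\beta\in k^\times$;
\item[(b)] $f=\pm D_m$ and $g=\pm D_n$;
\item[(c)] each of $f$ and $g$ is an additive polynomial plus a constant;
\item[(d)] $f(x^r)=\big(F(x)\big)^r$ and $g(x^r)=\big(G(x)\big)^r$, where $F$ and $G$ are additive polynomials and $r\ge2$ is prime to $p$.
\end{enumerate}
\end{thm}

\begin{proof}
We are in Case 1 of the proof of Theorem~\ref{main}. So there are a group model $(A,\Sigma)$ of $L$, with quotient map $\pi$, and affine maps $F,G$ lifting $f,g$. Also $s(f)>1$: otherwise $f=\mu\circ\phi_q$ with $\mu$ a M\"obius transformation, and Fact~\ref{lang} gives (2).

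Put $Z=\pi^{-1}(\infty)\cap A$. Since $f^{-1}(\infty)=\{\infty\}$, we have $F^{-1}(Z)\subseteq Z$. Every fiber of $F$ has $s(f)>1$ points, so the finite set $Z$ is empty. Thus $A$ is $\Gm$ or $\Ga$, and $\pi$ has no pole on $A$. Below we normalize $\pi$ by composing it with a polynomial of degree $1$, which amounts to conjugating $f$ and $g$.

Let $A=\Gm$. Then $|\Sigma|\le2$, and affine maps have the form $cx^{\pm m}$. If $\Sigma$ is trivial, we may assume $\pi=x$, after replacing $x$ by $x^{-1}$ on $A$ if necessary. This gives (a). Otherwise, after rescaling $x$, the group $\Sigma$ is generated by $x\mapsto x^{-1}$, and we may assume $\pi=x+x^{-1}$. For $F=cx^{\pm m}$, invariance of $\pi\circ F$ under $\Sigma$ forces $c^2=1$, and likewise for $G$. This gives (b).

Let $A=\Ga$. Affine maps are additive polynomials plus constants. The group $\Sigma$ embeds in $k^\times$, so it is cyclic of order $r$ prime to $p$ and fixes a point, which we take to be $0$. We may then assume $\pi=x^r$. If $r=1$, we have (c). If $r\ge2$, let $\zeta\ne1$ be an $r$th root of unity. Then $F(\zeta x)=\zeta'F(x)$ for an $r$th root of unity $\zeta'$, and $\zeta'\ne1$ by Lemma~\ref{linear}. Hence $F(0)=0$, and in the same way $G(0)=0$. This gives (d).
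\end{proof}

\begin{thebibliography}{99}

\bibitem{Br} A. Bridy, \emph{The Artin--Mazur zeta function of a dynamically affine rational map in positive characteristic}, J. Th\'eor. Nombres Bordeaux \textbf{28} (2016), 301--324.

\bibitem{CH} Z. Chatzidakis and E. Hrushovski, \emph{An invariant for difference field extensions}, Ann. Fac. Sci. Toulouse Math. (6) \textbf{21} (2012), 217--234.

\bibitem{Di} L. E. Dickson, \emph{Linear groups with an exposition of the Galois field theory}, Teubner, Leipzig, 1901.

\bibitem{DG} L. van den Dries and I. Goldbring, \emph{Locally compact contractive local groups}, J. Lie Theory \textbf{19} (2009), 685--695.

\bibitem{Er} A. Eremenko, \emph{Some functional equations connected with the iteration of rational functions}, Leningrad Math. J. \textbf{1} (1990), 905--919.

\bibitem{Fab} X. Faber, \emph{Finite $p$-irregular subgroups of $\PGL_2(k)$}, La Matematica \textbf{2} (2023), 479--522.

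\bibitem{Fa} P. Fatou, \emph{Sur l'it\'eration analytique et les substitutions permutables}, J. Math. Pures Appl. (9) \textbf{2} (1923), 343--384.

\bibitem{Ha} R. Hartshorne, \emph{Algebraic geometry}, Graduate Texts in Mathematics 52, Springer, 1977.

\bibitem{Hi} M. Hindry, \emph{Autour d'une conjecture de Serge Lang}, Invent. Math. \textbf{94} (1988), 575--603.

\bibitem{Ju} G. Julia, \emph{M\'emoire sur la permutabilit\'e des fractions rationnelles}, Ann. Sci. \'Ecole Norm. Sup. (3) \textbf{39} (1922), 131--215.

\bibitem{La} S. Lang, \emph{Algebraic groups over finite fields}, Amer. J. Math. \textbf{78} (1956), 555--563.

\bibitem{P1} F. Pakovich, \emph{On semiconjugate rational functions}, Geom. Funct. Anal. \textbf{26} (2016), 1217--1243.

\bibitem{P2} F. Pakovich, \emph{On algebraic curves $A(x)-B(y)=0$ of genus zero}, Math. Z. \textbf{288} (2018), 299--310.

\bibitem{P3} F. Pakovich, \emph{Commuting rational functions revisited}, Ergodic Theory Dynam. Systems \textbf{41} (2021), 295--320.

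\bibitem{Ri} J. F. Ritt, \emph{Permutable rational functions}, Trans. Amer. Math. Soc. \textbf{25} (1923), 399--448.

\bibitem{St} H. Stichtenoth, \emph{Algebraic function fields and codes}, 2nd ed., Graduate Texts in Mathematics 254, Springer, 2009.

\bibitem{Wi} G. Willis, \emph{The structure of totally disconnected, locally compact groups}, Math. Ann. \textbf{300} (1994), 341--363.

\bibitem{Za} U. Zannier, \emph{Ritt's second theorem in arbitrary characteristic}, J. Reine Angew. Math. \textbf{445} (1993), 175--203.

\end{thebibliography}

\end{document}
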